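\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Structure of Busemann concave spaces]{\bf Blow-up approach to the structure of Busemann concave spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a complete Busemann concave space of finite Hausdorff dimension has integer dimension $n$, carries a nontrivial $n$-dimensional Hausdorff measure, and is a Lipschitz manifold outside a closed $(n-1)$-rectifiable set. All its singular strata are rectifiable. No smoothness or convexity of the distance is assumed. The results hold in a larger class, which is closed under Gromov-Hausdorff limits and in which the volume is continuous.
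\end{abstract}

\maketitle

\section{Motivations}

The subject of this paper is the local structure of metric spaces whose curvature is bounded from below in a sense that does not exclude normed spaces. The model result is the structure theorem for Alexandrov spaces proved in \cite{BGP}.

\begin{theorem}[Burago, Gromov, Perelman '92]\label{thm:bgp}
Let $X$ be a complete Alexandrov space with curvature bounded below and of finite Hausdorff dimension $n$. Then: \\
(1) $n$ is an integer, it equals the topological dimension of $X$, and $\Hn$ is nontrivial and locally finite. \\
(2) An open dense subset of $X$ is a Lipschitz $n$-manifold, and its complement has Hausdorff dimension at most $n-1$.
\end{theorem}

The proof rests on angles, and the only normed spaces it covers are the Euclidean ones. A notion of curvature which does not refer to angles goes back to Busemann \cite{Bus}. A complete geodesic space is nonnegatively curved in his sense, or {\it Busemann concave}, if
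\begin{equation}\label{eq:busemann}
d(\gamma(t),\eta(t)) \geq t \, d(\gamma(1),\eta(1)), \qquad t \in [0,1],
\end{equation}
for all constant speed geodesics with $\gamma(0)=\eta(0)$. Examples include nonnegatively curved Alexandrov spaces and strictly convex Banach spaces.

Kell \cite{Kell} studied these spaces systematically. He showed that if the Hausdorff measure is nontrivial, then the space is doubling and satisfies a Poincar\'e inequality and the measure contraction property. Under the same hypothesis, rectifiability follows from a recent theorem of Li \cite{Li}, which improves on \cite{MMR}. The natural question is whether Theorem \ref{thm:bgp} holds for Busemann concave spaces, and in particular whether Kell's hypothesis is automatically satisfied in finite dimension. To our knowledge, the answer has been known only under further assumptions on the distance.

\begin{theorem}
$($\cite{HY1}$)$ Let $X$ be a finite-dimensional Busemann concave space which is $S$-concave and locally semi-convex. Then its dimension is an integer $n$, the measure $\Hn$ is nontrivial, $X$ is $n$-rectifiable, and almost every point has a unique tangent cone, which is a normed space.
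\end{theorem}

The theory is developed further in \cite{HY2}, still for $S$-concave spaces. Here, $S$-concavity is a uniform semiconcavity of squared distance functions, which provides a substitute for angles. For a normed space it means $2$-uniform smoothness, so it already fails in the plane with the $\ell^p$ norm, $1<p<2$.

We answer the question without any additional assumption. The method comes from G\'orny's proof \cite{Gor} of the Bourgain-Brezis-Mironescu formula in metric spaces. There, following Cheeger \cite{Che}, the blow-up of a Lipschitz function is trapped between the two Busemann functions of a line. These are shown to coincide, so the blow-up is linear. We apply this argument to distance functions. Cheeger's theorem needs a measure, which we do not yet have, and it gives information only almost everywhere, while a chart requires it at all nearby points and scales. We use a monotonicity property in its place: rescaled balls can only grow as the radius decreases, and when they do not grow, the geodesics towards two opposite points blow up to opposite directions.

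We work with {\it $\omega$-concave} spaces, in which \eqref{eq:busemann} is required only for one chosen geodesic between each pair of points, and only up to an error which vanishes at small scales. Section \ref{sec:prelim} contains the definition and the basic facts about tangents. In Section \ref{sec:main} we show that the set of vertices of a tangent cone is a normed space, and we denote by $\cS_k$ the set of points at which this space has dimension at most $k$. We then blow up distance functions and obtain the main result: \\
\\
{\bf Theorem \ref{thm:main}} {\it Let $X$ be an $\omega$-concave space, for instance a Busemann concave space, of finite Hausdorff dimension $n$. Then: \\
(1) $n$ is an integer, $\Hn$ is locally finite, and every nonempty open set has positive $\Hn$-measure and topological dimension $n$. \\
(2) The tangent cone is unique at every point. We have $X=\cS_n$, and each $\cS_k$ is covered by countably many bi-Lipschitz images of subsets of $\R^k$. \\
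(3) If $x \notin \cS_{n-1}$, then the tangent cone at $x$ is an $n$-dimensional normed space $V$. For every $\varepsilon>0$, a neighbourhood of $x$ is $(1+\varepsilon)$-bi-Lipschitz to an open subset of $V$.}
\\

Thus both parts of Theorem \ref{thm:bgp} hold, and so do Kell's conclusions for every finite-dimensional Busemann concave space. For Alexandrov spaces, rectifiability of the strata, with quantitative bounds, is proved in \cite{LiN}. In Section \ref{sec:comments} we prove volume convergence and rigidity, adapt the argument to nonpositive curvature, and discuss sharpness.

\section{Preliminaries}\label{sec:prelim}

Balls are closed and geodesics are parametrised by $[0,1]$ with constant speed. Unless stated otherwise, dimension means Hausdorff dimension. We define $\Hn$ using sums of $n$-th powers of diameters. Then the unit ball $B_V$ of any $n$-dimensional normed space $V$ has measure $2^n$, see \cite[Lemma 6]{Kir}.

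\subsection{Concave spaces}

Let $\omega:[0,\infty)\to[0,1]$ be nondecreasing and right-continuous, with $\omega(0)=0$.

\begin{definition}
A complete metric space $X$ is $\omega$-concave if one can choose, for all $x,y\in X$, a geodesic $\sigma_{xy}$ from $x$ to $y$ so that $\sigma_{yx}(t)=\sigma_{xy}(1-t)$ and
\begin{equation}\label{eq:concave}
d(\sigma_{xy}(t),\sigma_{xz}(t)) \geq (1-\omega(r))\, t\, d(y,z) \qquad \mbox{for } y,z\in B(x,r),\ t\in[0,1].
\end{equation}
If $\omega\equiv 0$, we call $X$ concave.
\end{definition}

No continuity of the choice is required. Every Busemann concave space is concave. We call $y\mapsto\sigma_{xy}(t)$ the contraction towards $x$ with ratio $t$.

\begin{lemma}\label{lem:packing}
Let $X$ be $\omega$-concave of dimension $D<\infty$, and let $\omega(3r)\leq 1/2$ and $0<\varepsilon\leq 2$. Then an $\varepsilon r$-separated subset of a ball $B(p,r)$ has at most $(32/\varepsilon)^D$ points. Moreover, $X$ is proper and every ball in $X$ has dimension $D$.
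\end{lemma}

\begin{proof}
Let $A\subset B(p,r)$ be $\varepsilon r$-separated with $M\geq 2$ points, and put $\lambda=\varepsilon/32$. We build a tree of points with root $p$. The children of a point $x$ of generation $k-1$ are the points $\sigma_{xa}(\lambda^k)$, $a\in A$. As long as $x\in B(p,2r)$, they lie within $3r\lambda^k$ of $x$ and are $\varepsilon r\lambda^k/2$-separated. By induction, all points of the tree lie in $B(p,2r)$, and the descendants of a point of generation $k$ stay within $4r\lambda^{k+1}$ of it.

By completeness, every branch converges. Two branches which first differ in generation $k$ have limits at distance at least $r\lambda^k(\varepsilon/2-8\lambda)=\varepsilon r\lambda^k/4$. So the set of limits admits a Lipschitz map onto $\{1,\dots,M\}^{\mathbb{N}}$ with the metric $\lambda^k$. The latter space has dimension $\log M/\log(1/\lambda)$, which gives the bound on $M$. Hence small balls are compact, and $X$ is proper by the Hopf-Rinow theorem.

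If $d(x,x')\leq r$, the contractions towards $x'$ map $B(x,r)$ into arbitrarily small balls around $x'$, with Lipschitz inverses. So all balls around $x'$ have dimension at least $\dim B(x,r)$. By symmetry and connectedness $\dim B(x,r)$ does not depend on $x$. It equals $D$, because countably many such balls cover $X$.
\end{proof}

\subsection{Limits and tangents}\label{sec:limits}

We take limits along a fixed nonprincipal ultrafilter. Let $X_j$ be pointed $\omega_j$-concave spaces of dimension at most $D$, where either $\omega_j=\omega$ for all $j$ or $\omega_j\to0$ pointwise. By Lemma \ref{lem:packing}, their ultralimit $Y$ is a proper geodesic space of dimension at most $D$, and it is the pointed Gromov-Hausdorff limit of a subsequence.

The space $Y$ is $\omega$-concave in the first case and concave in the second. To see this, fix one sequence $x_j\to x$ for each $x\in Y$, and set $\sigma_{xy}(t)=\lim\sigma_{x_jy_j}(t)$. In particular, the tangent cones $\lim\,(X,d/r_j,x)$, $r_j\to0$, of a finite-dimensional $\omega$-concave space are concave.

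{\bf Notation.} We write $K(x,r)$ for the ball $B(x,r)$ with the metric $d/r$ and the base point $x$. The distance $d_{GH}$ between such spaces is the pointed Gromov-Hausdorff distance, and $\cong$ denotes pointed isometry. Since our spaces are geodesic,
\begin{equation}\label{eq:continuity}
d_{GH}(K(x,r),K(y,r))\leq C\, d(x,y)/r
\end{equation}
with a universal constant $C$. For pointed compact spaces, we write $K\preceq K'$ if there is a map $f:K\to K'$ which preserves base points and is {\it noncontracting}, that is, $d(f(a),f(b))\geq d(a,b)$. The relation is transitive and passes to limits. By $\lambda K$ we mean $K$ with the metric multiplied by $\lambda$.

\begin{lemma}\label{lem:sandwich}
If $K\preceq K'\preceq K$, then every noncontracting map $f:K\to K'$ is a surjective isometry.
\end{lemma}

\begin{proof}
Let $g:K'\to K$ be noncontracting. A noncontracting self-map of a compact metric space is a surjective isometry \cite[Section 1.6]{BBI}. Apply this to $g\circ f$ and to $f\circ g$.
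\end{proof}

Let $X$ be $\omega$-concave and finite-dimensional. The contraction with ratio $s/r$ shows that, for $0<s<r$,
\begin{equation}\label{eq:monotone}
(1-\omega(r))\,K(x,r)\preceq K(x,s).
\end{equation}
By Lemma \ref{lem:packing}, the spaces $K(x,r)$ have limit points as $r\to0$. By \eqref{eq:monotone} and Lemma \ref{lem:sandwich}, any two of these are isometric. So the limit
$$K(x,0)=\lim_{r\to0}K(x,r)$$
exists, and \eqref{eq:monotone} also holds for $s=0$.

In any tangent cone at $x$, the ball of radius $r$ around the base point is isometric to $rK(x,0)$. A pointed proper space is determined by these balls, by the Arzel\`a-Ascoli theorem. Hence the tangent cone is unique, as Kell \cite{Kell} showed for doubling Busemann concave spaces.

\subsection{Balls in normed spaces}

We use Mankiewicz's theorem \cite{Man}: a surjective isometry between two open balls, or two closed balls, of normed spaces is the restriction of an affine isometry. We also use that the unit balls of $n$-dimensional normed spaces form a compact family, both for the Banach-Mazur distance and for $d_{GH}$.

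\begin{lemma}\label{lem:maximal}
Let $V$ and $W$ be normed spaces of the same finite dimension $n$. If $B_V\preceq K\preceq B_W$, then $K\cong B_V$.
\end{lemma}

\begin{proof}
The inverse of a noncontracting map $B_V\to B_W$ extends to a $1$-Lipschitz map $g$ from a closed set $A\subset B_W$ onto $B_V$. As $\Hn(B_V)=\Hn(B_W)$, we have $A=B_W$. By Rademacher's theorem, $Dg$ exists a.e. and has norm at most one, so its Jacobian with respect to $\Hn$ is at most one. By the area formula, the Jacobian equals one a.e. At such a point $Dg(B_W)\subset B_V$ and both sets have the same volume, so $Dg$ is an isometry. Hence $B_W\cong B_V$, and Lemma \ref{lem:sandwich} applies.
\end{proof}

\section{Blow-up approach}\label{sec:main}

We begin with some spaces to which the results apply.

\begin{example}\label{ex:spaces}
Every closed convex subset of a Banach space is concave, with $\sigma_{xy}$ the linear segment. Complete Alexandrov spaces with curvature bounded below are $\omega$-concave by triangle comparison. A compact smooth reversible Finsler manifold is $\omega$-concave for some $\omega$, because its exponential maps are $(1+o(1))$-bi-Lipschitz on balls of radius $r\to0$, uniformly in the centre.
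\end{example}

The argument has three steps. We first describe the vertices of a tangent cone, then identify the blow-ups of distance functions along them, and finally turn this information into charts. Stratifying by the set of vertices is a standard device, see for instance \cite{Whi}.

\begin{definition}
A point $y$ of a metric space $Y$ is a vertex if $K(y,r)\cong K(y,1)$ for all $r>0$. The spine of $Y$ is the set of its vertices.
\end{definition}

The definition involves only the metric. So the spine is invariant under bijections of $Y$ which multiply all distances by a constant. For our spaces it is closed, by \eqref{eq:continuity}. The base point of a tangent cone is a vertex.

\begin{lemma}\label{lem:vertex}
Let $Y$ be a finite-dimensional concave space with a vertex $o$, and let $K=K(o,1)$. \\
(1) The map $z\mapsto\sigma_{oz}(1/2)$ is a bijection of $Y$ which halves all distances. \\
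(2) A point $w\in Y$ is a vertex if and only if $K(w,0)\cong K$. In this case $K(w,r)\cong K$ for all $r$.
\end{lemma}

\begin{proof}
For each $r$, the map in (1) is noncontracting from $K(o,r)$ to $K(o,r/2)$, so it is a surjective isometry by Lemma \ref{lem:sandwich}. For (2), note that $K(w,r)\to K$ as $r\to\infty$, by \eqref{eq:continuity}. Hence \eqref{eq:monotone} gives $K\preceq K(w,r)\preceq K(w,0)$ for all $r$. Both implications follow, using Lemma \ref{lem:sandwich} again.
\end{proof}

The next statement is related to the characterisation of normed spaces in \cite{GM}. The middle step of its proof is V\"ais\"al\"a's argument \cite{Vai} for the Mazur-Ulam theorem.

\begin{proposition}\label{prop:spine}
Let $Y$ be a finite-dimensional concave space with a vertex $o$. Then its spine $Z$ is isometric to a finite-dimensional normed space with origin $o$, in which $\sigma_{xy}(1/2)=(x+y)/2$.
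\end{proposition}

\begin{proof}
Write $m(x,y)=\sigma_{xy}(1/2)=m(y,x)$. For $x\in Z$, the map $m(x,\cdot)$ is a bijection of $Z$ which halves distances, by Lemma \ref{lem:vertex}. For $x,y\in Z$, let $s_y(x)\in Z$ be the point with $m(x,s_y(x))=y$. Then $s_y$ is an involution of $Z$ which fixes $y$, and
\begin{equation}\label{eq:reflection}
d(s_y(x),x)=2d(x,y),\qquad d(s_y(x),s_{y'}(x))=2d(y,y').
\end{equation}
It is an isometry. Indeed, let $x'=s_y(x)$ and $z'=s_y(z)$. Applying $m(x,\cdot)$ to the pair $x',z'$ and $m(z',\cdot)$ to the pair $z,x$, we get
$$d(x',z')=2d(y,m(x,z'))=d(z,x).$$

Next, we claim that every surjective isometry $f$ of $Z$ preserves $m$. Fix $a,b\in Z$ and $c=m(a,b)$. Let $G$ be the group of surjective isometries of $Z$ fixing $a$ and $b$, and let $\lambda=\sup_{g\in G}d(g(c),c)\leq 2d(a,c)$. If $g\in G$, then $g^*=s_c\,g^{-1}s_c\,g\in G$, and
$$d(g^*(c),c)=d(s_c(g(c)),g(c))=2d(g(c),c).$$
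Hence $\lambda=0$. Put $c'=m(f(a),f(b))$. The map $s_cf^{-1}s_{c'}f$ belongs to $G$, so it fixes $c$. This means that $s_{c'}$ fixes $f(c)$, and so $f(c)=c'$ by \eqref{eq:reflection}.

Let $\Gamma$ be the group of surjective isometries of $Z$ with bounded displacement. If $g\in\Gamma$ fixes $o$, it commutes with $m(o,\cdot)$ and with its inverse. The inverse doubles displacements, so $g$ is the identity. On the other hand, $\tau_x=s_{m(o,x)}s_o$ sends $o$ to $x$, and it has constant displacement by \eqref{eq:reflection}. Therefore $\Gamma=\{\tau_x:x\in Z\}$. Since $s_o\tau_xs_o=\tau_x^{-1}$, inversion is an automorphism of $\Gamma$, so $\Gamma$ is abelian.

Thus $x+y=\tau_x(y)$ makes $Z$ an abelian group with an invariant metric. We have $s_o(z)=\tau_z^{-1}(o)=-z$ and $s_y=\tau_ys_o\tau_y^{-1}$, so $s_y(z)=2y-z$. In particular $x\mapsto 2x=s_x(o)$ is a bijection which doubles $\|x\|=d(o,x)$. By the triangle inequality, $\|qx\|=|q|\,\|x\|$ for all dyadic rationals $q$. As $Z$ is complete, it is a real normed space. As it is proper, it has finite dimension.
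\end{proof}

We now come to the central step. The base points $y_j$ below are arbitrary, rather than typical for some measure. The coordinates are distance functions, as for the strainer maps of \cite{BGP}. They are taken in directions where the norm is differentiable, because there the two Busemann functions of a line are opposite to each other.

\begin{lemma}\label{lem:blowup}
Let $C$ be a finite-dimensional concave space with a vertex $o$ and spine $V$, and let $K=K(o,1)$. Let $X_j$ be $\omega_j$-concave spaces of uniformly bounded dimension, with $\omega_j(2)\to0$ and $K(x_j,1)\to K$. Then there are uniformly Lipschitz maps $F_j:X_j\to V$ with the following property, which also holds along every subsequence. Let $d(y_j,x_j)\to0$ and $\rho_j\to0$, and set
$$(Y,y)=\lim\,(X_j,d/\rho_j,y_j),\qquad F=\lim\frac{F_j-F_j(y_j)}{\rho_j}.$$
If $K(y,r)\cong K$ for all $r$, then $F$ maps the spine of $Y$ isometrically onto $V$.
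\end{lemma}

\begin{proof}
Let $k=\dim V$. If $k=0$, we take $F_j=0$; the claim holds because $(Y,y)\cong(C,o)$. Let $k\geq1$. The norm of $V$ is differentiable on a dense set, and its derivative $\ell$ at a unit vector $v$ satisfies $\ell(v)=\|\ell\|=1$. So these derivatives have no common kernel. Choose unit vectors $v_1,\dots,v_k$ at which the derivatives $\ell_1,\dots,\ell_k$ exist and are independent, and let $L=(\ell_1,\dots,\ell_k):V\to\R^k$.

For each $w\in K$, fix points $w_j\in B(x_j,1)$ so that $o_j=x_j$ and $d(w_j,w'_j)\to d(w,w')$. Let $p^\pm_{i,j}$ be the points corresponding to $\pm v_i$, and define
$$F_j=L^{-1}\big(d(p^-_{1,j},\cdot),\dots,d(p^-_{k,j},\cdot)\big).$$
Let $Y$ be as in the statement; it is concave. Let $Z$ be its spine, viewed as a normed space with origin $y$. Consider the $1$-Lipschitz functions on $Y$ given by
$$u_i^\pm=\lim\frac{d(p^\pm_{i,j},\cdot)-d(p^\pm_{i,j},y_j)}{\rho_j}.$$

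Fix $z\in Z$, a sequence $z_j\to z$ and $s>0$. Define $h:K\to Y$ by
$$h(w)=\lim\sigma_{z_jw_j}(s\rho_j).$$
Since $d(z_j,x_j)\to0$, we have $d(z,h(w))=s\,d(o,w)$. By \eqref{eq:concave}, $h$ is a noncontracting map from $K$ to $K(z,s)$. By Lemma \ref{lem:vertex}(2), $K(z,s)\cong K$, so $h$ is a surjective isometry by Lemma \ref{lem:sandwich}.

The criterion for vertices in Lemma \ref{lem:vertex}(2) is local. So $h$ maps the open unit ball of $V$ onto the open ball in $Z$ with centre $z$ and radius $s$. By Mankiewicz's theorem and continuity, there is a linear surjective isometry $A_{z,s}:V\to Z$ such that $h(w)=z+sA_{z,s}w$ for $w\in B_V$.

The point $\sigma_{z_jp^\pm_{i,j}}(s\rho_j)$ lies on a geodesic from $z_j$ to $p^\pm_{i,j}$ whose length tends to one. Hence
$$u_i^\pm(z\pm sA_{z,s}v_i)=u_i^\pm(z)-s.$$
As $u_i^\pm$ is $1$-Lipschitz, for every $a\in Z$ we obtain
$$u_i^\pm(z+a)\leq u_i^\pm(z)+\|sv_i\mp A_{z,s}^{-1}a\|-s.$$
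Let $s\to\infty$ along a sequence for which $A_{z,s}$ converges to an isometry $A_z$. Since the norm is differentiable at $v_i$, the Busemann functions on the right are linear, and
\begin{equation}\label{eq:trap}
u_i^\pm(z+a)\leq u_i^\pm(z)\mp\ell_i(A_z^{-1}a)\qquad\mbox{for all } z,a\in Z.
\end{equation}
Adding the two inequalities, we see that $u_i^++u_i^-$ attains its maximum over $Z$ at every point of $Z$. It is therefore constant on $Z$, and it vanishes at $y$. Now \eqref{eq:trap} with $z=y$ gives
$$\ell_i(A_y^{-1}a)\leq-u_i^+(a)=u_i^-(a)\leq\ell_i(A_y^{-1}a).$$
This holds for every $i$, so $F=A_y^{-1}$ on $Z$.
\end{proof}

To use the Lemma, we need points whose tangent cone consists entirely of vertices. In the absence of a measure, we find them by Baire category.

\begin{proposition}\label{prop:dimension}
Let $X$ be $\omega$-concave of dimension $n<\infty$. Then $n$ is an integer, and the tangent cone is an $n$-dimensional normed space on a dense set of points. Moreover, for all $x\in X$ and $r\geq0$ with $\omega(r)<1$ there is an $n$-dimensional normed space $W$ such that
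\begin{equation}\label{eq:bishop}
(1-\omega(r))\,K(x,r)\preceq B_W.
\end{equation}
In particular, $\Hn(B(x,r))\leq(1-\omega(r))^{-n}(2r)^n$ for such $r>0$.
\end{proposition}

\begin{proof}
The map $x\mapsto K(x,0)$ is the pointwise limit of the continuous maps $x\mapsto K(x,1/i)$. By Baire's theorem, its points of continuity are dense. Let $x$ be one of them, and put $K=K(x,0)$ and $Y=\lim\,(X,d/r_j,x)$ with $r_j\to0$.

Take $y=\lim y_j\in Y$ and set $R_j=\sqrt{r_j}$. Then $K(y_j,R_j)\to K$ by \eqref{eq:continuity}, and $K(y_j,0)\to K$ by the choice of $x$. For fixed $r>0$, we apply \eqref{eq:monotone} to the radii $R_j>rr_j>0$ and pass to the limit. This gives $K\preceq K(y,r)\preceq K$. So every point of $Y$ is a vertex, and $Y$ is a normed space by Proposition \ref{prop:spine}.

We know that $\dim Y\leq n$. On the other hand, \eqref{eq:monotone} with $s=0$ shows that a small ball around $x$ is a Lipschitz image of a subset of $Y$. By Lemma \ref{lem:packing}, $\dim Y\geq n$. This proves the first assertion.

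At the points just found, \eqref{eq:bishop} is \eqref{eq:monotone} with $s=0$. For $r>0$ it extends to all $x$ by density, \eqref{eq:continuity} and compactness of the family of unit balls. The case $r=0$ follows by letting $r\to0$.
\end{proof}

We call $x$ {\it regular} if its tangent cone is an $n$-dimensional normed space. The next result says that flatness at one scale is enough to produce a chart.

\begin{proposition}\label{prop:chart}
For every $n$ and $\varepsilon\in(0,1)$ there is $\delta>0$ with the following property. Let $X$ be $\omega$-concave of dimension $n$ and let $V$ be an $n$-dimensional normed space. Suppose that $\omega(2R)\leq\delta$ and $d_{GH}(K(x,R),B_V)\leq\delta$. Then there is a map $F:B(x,\delta R)\to V$ such that
$$(1-\varepsilon)\,d(y,z)\leq\|F(y)-F(z)\|\leq(1+\varepsilon)\,d(y,z),$$
and $F(B(y,\rho))\supset B(F(y),(1-\varepsilon)\rho)$ whenever $d(x,y)+\rho\leq\delta R$.
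\end{proposition}

\begin{proof}
Suppose not, and take counterexamples $X_j,x_j,V_j$ with $\delta_j\to0$, rescaled so that $R=1$. We may assume that $V_j\to V$ in the Banach-Mazur distance, so $K(x_j,1)\to B_V$. It suffices to construct the maps for large $j$ with values in $V$ and with $\varepsilon'=\varepsilon/2$. Let $F_j$ be given by Lemma \ref{lem:blowup} with $C=V$.

Let $y_j\in B(x_j,\delta_j)$ and $0<\rho_j\leq2\delta_j$, and let $Y$ and $F$ be as in that Lemma. For $z=\lim z_j\in Y$ we have $K(z_j,1)\to B_V$. By \eqref{eq:monotone} and \eqref{eq:bishop}, for every $r>0$ there is an $n$-dimensional $W$ with $B_V\preceq K(z,r)\preceq B_W$. So $K(z,r)\cong B_V$ by Lemma \ref{lem:maximal}. Hence the spine of $Y$ is all of $Y$, and $F:Y\to V$ is a surjective isometry.

This holds for all choices of $y_j$ and $\rho_j$, and along every subsequence. Consequently, for large $j$, all $y\in B(x_j,\delta_j)$ and all $0<\rho\leq2\delta_j$: \\
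(a) $\big|\,\|F_j(z)-F_j(y)\|-d(y,z)\big|\leq\varepsilon'\rho$ for $z\in B(y,\rho)$; \\
(b) every point of $B(F_j(y),\rho)$ is within $\varepsilon'\rho$ of $F_j(B(y,\rho))$.

Taking $\rho=d(y,z)$ in (a) gives the bi-Lipschitz bounds. For the inclusion, let $d(x_j,y)+\rho\leq\delta_j$ and $\|w-F_j(y)\|\leq(1-\varepsilon')\rho$. Put $z_0=y$ and $t_i=(1-\varepsilon')(\varepsilon')^i\rho$. By (b), we find inductively $z_{i+1}\in B(z_i,t_i)$ with $\|w-F_j(z_{i+1})\|\leq t_{i+1}$. These points remain in $B(y,\rho)$ and converge to a preimage of $w$. This contradicts the choice of $X_j$.
\end{proof}

The same coordinates work at singular points, provided that we restrict them to points with nearly the same tangent cone. Recall that $\cS_k$ is the set of points whose tangent cone has a spine of dimension at most $k$.

\begin{proposition}\label{prop:strata}
Let $X$ be $\omega$-concave and finite-dimensional. Then $\cS_k$ is covered by countably many bi-Lipschitz images of subsets of $\R^k$.
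\end{proposition}

\begin{proof}
Let $K$ be the unit ball of the tangent cone at a point of $\cS_k$, and let $V$ be the spine of this cone. Set
$$E(K,\delta,R)=\{y\in X:\ d_{GH}(K(y,r),K)\leq\delta\ \mbox{ for all } 0<r\leq R\}.$$
We claim that there is $\delta=\delta(K)>0$ such that, if $\omega(2R)\leq\delta$ and $x\in E=E(K,\delta,R)$, then $E\cap B(x,\delta R)$ admits a $2$-bi-Lipschitz embedding in $V$.

Otherwise, take counterexamples $E_j$, $x_j$ with $\delta_j\to0$, and rescale so that $R_j=1$. Then $K(x_j,1)\to K$, so Lemma \ref{lem:blowup} provides maps $F_j$. There are distinct points $y_j,y_j'\in E_j\cap B(x_j,\delta_j)$ whose distance $\rho_j$ is distorted by $F_j$ by a factor greater than $2$. In the blow-up $Y$, the limits $y$ and $y'$ are at distance one. By the definition of $E_j$, we have $K(y,r)\cong K(y',r)\cong K$ for all $r$. So both points lie in the spine, on which $F$ is an isometry. This contradiction proves the claim.

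The Gromov-Hausdorff space is separable. Hence there are countably many $K_i$ as above such that, for each $x\in\cS_k$, we have $d_{GH}(K(x,0),K_i)<\delta(K_i)$ for some $i$. Then $x\in E(K_i,\delta(K_i),1/l)$ for all large integers $l$. As $X$ is separable, for large $l$ each of these sets is a countable union of pieces of the type in the claim.
\end{proof}

We can now assemble the main result.

\begin{theorem}\label{thm:main}
Let $X$ be an $\omega$-concave space, for instance a Busemann concave space, of finite Hausdorff dimension $n$. Then: \\
(1) $n$ is an integer, $\Hn$ is locally finite, and every nonempty open set has positive $\Hn$-measure and topological dimension $n$. \\
(2) The tangent cone is unique at every point. We have $X=\cS_n$, and each $\cS_k$ is covered by countably many bi-Lipschitz images of subsets of $\R^k$. \\
(3) If $x \notin \cS_{n-1}$, then the tangent cone at $x$ is an $n$-dimensional normed space $V$. For every $\varepsilon>0$, a neighbourh/ood of $x$ is $(1+\varepsilon)$-bi-Lipschitz to an open subset of $V$.
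\end{theorem}

\begin{proof}
Tangent cones are unique and have dimension at most $n$ by Section \ref{sec:limits}, so $X=\cS_n$. Together with Proposition \ref{prop:strata}, this proves (2).

If $x\notin\cS_{n-1}$, the spine $V$ of the tangent cone has dimension $n$. By \eqref{eq:bishop}, $B_V\preceq K(x,0)\preceq B_W$, so $K(x,0)\cong B_V$ by Lemma \ref{lem:maximal}. Thus $x$ is regular, and Proposition \ref{prop:chart} applies for small $R$. This proves (3).

By Proposition \ref{prop:dimension}, $n$ is an integer, $\Hn$ is locally finite, and regular points are dense. So every nonempty open set contains a bi-Lipschitz copy of an open subset of $\R^n$. Since the topological dimension does not exceed the Hausdorff dimension \cite{HW}, (1) follows.
\end{proof}

In particular, the union of the neighbourhoods in (3), with $\varepsilon=1$, contains an open dense Lipschitz $n$-manifold whose complement lies in $\cS_{n-1}$. Combining (1) with \cite{Kell}, we also see that every Busemann concave space of dimension $n<\infty$ satisfies $\mathrm{MCP}(0,n)$ and a Poincar\'e inequality with respect to $\Hn$.

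\section{Comments and extensions}\label{sec:comments}

\subsection{Convergence and rigidity of volume}

The constant $\delta$ in Proposition \ref{prop:chart} does not depend on the space or on the norm. This yields the analogue of the volume convergence theorem of \cite{BGP}. Note first that, by \eqref{eq:monotone},
\begin{equation}\label{eq:bg}
\Hn(B(x,s))\geq\Big((1-\omega(r))\,\frac{s}{r}\Big)^n\,\Hn(B(x,r)),\qquad 0<s<r.
\end{equation}
So $\Hn$ is locally doubling on an $n$-dimensional $\omega$-concave space.

\begin{corollary}
Let $X_j$ be $n$-dimensional $\omega$-concave spaces which converge to $X$ in the pointed Gromov-Hausdorff sense. Then $X$ is $\omega$-concave of integer dimension at most $n$, and the measures $\Hn$ of $X_j$ converge weakly to the measure $\Hn$ of $X$.
\end{corollary}

\begin{proof}
The first assertion follows from Section \ref{sec:limits} and Theorem \ref{thm:main}. By Proposition \ref{prop:dimension}, the measures have subsequential limits $\mu$, and $\mu(B(x,r))\leq Cr^n$ for small $r$. So $\mu\ll\Hn$, which settles the case $\dim X<n$.

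Let $\dim X=n$, let $x\in X$ be regular with tangent cone $V$, and let $x_j\to x$. Given $\varepsilon$, choose $R$ with $\omega(2R)\leq\delta$ and $d_{GH}(K(x,R),B_V)<\delta$. Then Proposition \ref{prop:chart} applies at $x$, and at $x_j$ for large $j$. For $\rho\leq\delta R$, it shows that $\Hn(B(x,\rho))$ and $\Hn(B(x_j,\rho))$ differ from $(2\rho)^n$ by a factor of at most $(\frac{1+\varepsilon}{1-\varepsilon})^n$. Hence $\mu(B(x,\rho))/\Hn(B(x,\rho))\to1$ as $\rho\to0$. Almost every point is regular, so $\mu=\Hn$ by the Lebesgue differentiation theorem.
\end{proof}

For concave spaces we can also treat the case of equality in Proposition \ref{prop:dimension}. A related rigidity theorem for the opposite curvature condition appears in \cite{FT}.

\begin{corollary}
Let $X$ be concave of dimension $n$. If $\Hn(B(x,r))/(2r)^n\to1$ as $r\to\infty$ for some $x$, then $X$ is a normed space.
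\end{corollary}

\begin{proof}
By \eqref{eq:bg} and Proposition \ref{prop:dimension}, $\Hn(B(y,r))=(2r)^n$ for all $y$ and $r$. Fix $r$ and rescale so that $r=1$. By \eqref{eq:bishop}, there is a $1$-Lipschitz map $g$ from a closed subset of some $B_W$ onto $B(x,1)$, with $g(0)=x$. The volumes are equal, so $g$ is defined on all of $B_W$ and $\Hn(g(A))=\Hn(A)$ for compact $A$. It follows that $g$ maps each ball contained in $B_W$ onto the ball of the same radius around the image of its centre.

Let $\|w\|,\|w'\|\leq1/3$ and $\rho=\|w-w'\|/2$. The balls of radius $\rho$ around $w$ and $w'$ lie in $B_W$ and meet in a null set, so their images also meet in a null set. As $X$ is geodesic, $d(g(w),g(w'))\geq2\rho$. Hence $K(x,1/3)\cong B_W$.

Thus every $K(x,r)$ is the unit ball of an $n$-dimensional normed space. By \eqref{eq:monotone} and Lemma \ref{lem:maximal}, these balls are all isometric.
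\end{proof}

\subsection{Spaces with nonpositive curvature}

The sign in \eqref{eq:concave} entered Lemma \ref{lem:blowup} only through the monotonicity of $K(x,r)$, so the method also applies to the opposite inequality. A geodesic space is {\it Busemann convex} if \eqref{eq:busemann} holds with $\leq$. Its geodesics $\sigma_{xy}$ are then unique, and
\begin{equation}\label{eq:conical}
d(\sigma_{xy}(t),\sigma_{x'y'}(t))\leq(1-t)\,d(x,x')+t\,d(y,y').
\end{equation}
For spaces with extendable geodesics, the topological theory is developed in \cite{FG}. The following statement is known for CAT(0) spaces \cite{LN}.

\begin{corollary}
Let $X$ be a proper Busemann convex space in which every geodesic extends to a line. Then each $\cS_k$ is covered by countably many bi-Lipschitz images of subsets of $\R^k$, and the Hausdorff dimension of $X$ equals its topological dimension.
\end{corollary}

\begin{proof}
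The contraction $K(x,r)\to K(x,s)$ is now $1$-Lipschitz and onto, so $K(x,s)\preceq K(x,r)$ for $s<r$. This replaces both \eqref{eq:monotone} and the compactness given by Lemma \ref{lem:packing}. Inequality \eqref{eq:conical} and the surjectivity of the contractions pass to limits. In particular, $K(x,0)$ exists and tangent cones are unique and proper.

A $1$-Lipschitz surjection between isometric compact spaces is an isometry \cite[Section 1.6]{BBI}. We use this in place of Lemma \ref{lem:sandwich} for the map in Lemma \ref{lem:vertex}(1) and for the map $h$ in Lemma \ref{lem:blowup}. In Lemma \ref{lem:vertex}(2), the chain becomes $K(w,0)\preceq K(w,r)\preceq K$. With these changes, the proofs of Proposition \ref{prop:spine}, Lemma \ref{lem:blowup} and Proposition \ref{prop:strata} go through as written. This gives the first assertion.

It remains to show that $X$ has topological dimension at least $k$ if the tangent cone $\lim X_j$, where $X_j=(X,d/r_j,x)$, has a $k$-dimensional spine $V$. The limit geodesics are compatible with passing to subsegments. So, by Proposition \ref{prop:spine}, those in $V$ are linear segments. Take a $k$-simplex $\Delta\subset V$, approximate its vertices in $X_j$, and join them inductively by geodesic cones. By \eqref{eq:conical}, this gives continuous maps $\varphi_j:\Delta\to X_j$ which converge uniformly to the inclusion.

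Let $N\subset\Delta$ be a fine finite net. Extend the inverse of $\varphi_j|_N$ to a map $\psi_j:X_j\to V$, with a Lipschitz constant depending only on $V$. For a suitable $j$, the map $\psi_j\circ\varphi_j$ is as close to the identity as we wish. By Brouwer's theorem, the barycentre of $\Delta$ is then a stable value of $\psi_j$. Hence $X$ has topological dimension at least $k$, see \cite[Chapter VI]{HW}.
\end{proof}

\subsection{Sharpness}

We end with examples showing that the singular set in Theorem \ref{thm:main} can be neither removed nor made smaller.

\begin{example}
Let $X=\R^k\times[0,\infty)^{n-k}$ with the $\ell^p$ norm, where $1<p<\infty$. This space is Busemann concave and $\cS_k=\R^k\times\{0\}$, so the dimension of each stratum is optimal. For $k=n-1$, no point of $\cS_{n-1}$ has a neighbourhood homeomorphic to $\R^n$. If $p<2$ and $n\geq2$, the space is not $S$-concave, so it is not covered by \cite{HY1,HY2}.

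Singularities other than boundary points also occur. The $\ell^2$ product of a strictly convex normed space with the Euclidean cone over $\R P^2$ is Busemann concave, and it is not a manifold with boundary.
\end{example}

Two questions are not addressed here. The first is whether every singular point has a conical neighbourhood, as it does in an Alexandrov space. The second is whether all regular tangent cones of a Busemann concave space are isometric to each other. For general $\omega$ they need not be, as the Finsler manifolds in Example \ref{ex:spaces} show.

\end{document}
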